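# Sharp stability and rigidity of the isoperimetric inequality in arbitrary CD(0,N) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a $\mathsf{CD}(0,N)$ space with Euclidean volume growth. We prove that a set with isoperimetric deficit $\delta$ differs from a metric ball by at most a fraction $C(N)\,\delta^{\min\{1/2,\,1/N\}}$ of its measure. The constant depends only on $N$. The exponent is optimal for every $N\ge2$, and for integer $N$ it is already optimal among smooth manifolds. No non-branching hypothesis is made. In particular, the rigidity theorem of Cavalletti and Manini extends to all $\mathsf{CD}(0,N)$ spaces with Euclidean volume growth and all sets of finite measure.

## 1. Introduction

Throughout, $1<N<\infty$ and $(X,d,m)$ is a $\mathsf{CD}(0,N)$ space in the sense of Lott–Sturm–Villani [LV, St], with $\operatorname{supp}m=X$. We assume Euclidean volume growth:
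$$\theta:=\lim_{R\to\infty}\frac{m(B_R(x))}{R^N}=\omega_N\,\mathsf{AVR}_X>0 .$$
For a Borel set $E$ with $0<m(E)<\infty$, put
$$\delta(E)=\frac{\operatorname{Per}(E)}{N\theta^{1/N}m(E)^{(N-1)/N}}-1,\qquad \rho=\Big(\frac{m(E)}{\theta}\Big)^{1/N},\qquad \operatorname{Asym}(E)=\inf_{o\in X,\ s>0}\frac{m(E\triangle B_s(o))}{m(E)} .$$
The sharp isoperimetric inequality states that $\delta(E)\ge0$. In this generality it is due to Balogh and Kristály [BK], following the Riemannian results in [AFM, Br].

### Previous results

*Equality.* The case $\delta(E)=0$ was treated by Brendle [Br] for manifolds, and by Antonelli, Pasqualetto, Pozzetta and Semola [APPS] for noncollapsed $\mathsf{RCD}$ spaces. Cavalletti and Manini [CMa] proved that if $X$ is **essentially non-branching**, $E$ is **bounded** and $\delta(E)=0$, then $E$ is a ball and $m$ is a cone measure about its centre.

Boundedness was later removed. This was done in [APPV] for $\mathsf{RCD}$ spaces, and it follows from Pasqualetto–Rajala [PR, Theorem 1.3] for essentially non-branching spaces. Manini [Ma] treated irreversible Finsler manifolds, which we do not consider. Among metric measure spaces, [CMa] combined with [PR] is the most general result I know. It excludes spaces as simple as $(\mathbb R^N,\|\cdot\|_\infty)$.

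*Stability.* The estimate $\operatorname{Asym}\le C\delta^{1/2}$ holds in Euclidean and normed spaces [FuMP, FiMP]. It also holds in convex and weighted convex cones, with a constant depending on the cone and the weight [FI, CGPRS]. For essentially non-branching spaces of positive curvature there is a quantitative Lévy–Gromov inequality [CMM]; see also [FV] for Sobolev inequalities. Under nonnegative Ricci curvature and Euclidean volume growth, the general stability results I know are qualitative and rest on compactness [APPS, NV]. I know of no rate in this setting, even for manifolds.

### New results

Set $\beta=\min\{1/2,1/N\}$.

**Theorem A (stability).** *There are $\delta_0,C>0$, depending only on $N$, with the following property. If $0<m(E)<\infty$ and $\delta=\delta(E)\le\delta_0$, then there is $o\in X$ such that*
$$m(E\triangle B_\rho(o))\le C\delta^{\beta}\,m(E),\tag{1.1}$$
$$\theta s^N\le m(B_s(o))\le\theta\big(s+C\delta^\beta\max\{s,\rho\}\big)^N\quad\text{for all }s>0.\tag{1.2}$$
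*Since $\operatorname{Asym}\le1$, it follows that $\operatorname{Asym}(E)\le C(N)\,\delta(E)^\beta$ for every $E$ of finite positive measure.*

**Theorem B (rigidity).** *We have $\delta(E)=0$ if and only if there is $o\in X$ such that $E=B_\rho(o)$ up to a null set and $m(B_s(o))=\theta s^N$ for all $s>0$. The point $o$ is determined by $E$. Moreover, there is a probability measure $\mathfrak q$ on the unit-speed geodesic rays $\gamma:[0,\infty)\to X$ issuing from $o$ such that*
$$m=\int\gamma_\#\big(N\theta\,t^{N-1}dt\big)\,\mathfrak q(d\gamma).\tag{1.3}$$

**Theorem C (optimality).** *For each real $N\ge2$ there are $c>0$, $\mathsf{CD}(0,N)$ spaces $X_j$ with $\theta\ge c$, and sets $E_j\subset X_j$ such that*
$$0<\delta(E_j)\to0,\qquad \operatorname{Asym}(E_j)\ge c\,\delta(E_j)^{1/N}.$$
*If $N$ is an integer, the $X_j$ can be taken to be smooth complete $N$-manifolds without boundary, with nonnegative sectional curvature and the Riemannian volume.*

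Thus for $N>2$ the Euclidean exponent $1/2$ fails in this class, and the correct exponent is $1/N$. For $1<N<2$ we make no claim of optimality.

### Method

Needle decompositions are not available in branching spaces, and we do not use them.

First, Ekeland's principle replaces $E$ by a 1-Lipschitz function $u$ whose level sets near $\{u=0\}$ have almost constant mean curvature in a weak sense (§5). This step is in the spirit of the selection principle of Cicalese and Leonardi [CL].

Next, we prove a two-sided Heintze–Karcher inequality for $u$. The tools are a Brunn–Minkowski inequality for level sets and the max-flow min-cut theorem (§§3–4).

Finally, this inequality shows that a large ball about a minimum point of $u$ lies almost entirely in $E$ (§6). Using Heintze–Karcher on both sides of a minimizer goes back to Gromov [Gr], and was applied to the equality case in [APPS]. Here the first-order errors from the two sides cancel, which gives the sharp exponent.

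## 2. Preliminaries

Write $n=N-1$ and $F^t=\{d(\cdot,F)<t\}$, and let $|\pi|$ be the mass of a measure $\pi$. Constants $C$ and $O(\cdot)$ depend only on $N$. We use the following known facts.

**(P1)** [St] The space $X$ is proper and geodesic, and $r\mapsto m(B_r(x))/r^N$ is nonincreasing. Hence $m(B_r(x))\ge\theta r^N$.

**(P2)** [LV, St] For a probability measure $\mu=fm+\mu^{\rm sing}$, let $U(\mu)=\int f^{1-1/N}dm$. This functional is weakly upper semicontinuous on measures supported in a fixed compact set. Any two compactly supported probabilities $\mu_0,\mu_1\ll m$ are joined by a $W_2$-optimal plan $\Pi$ on geodesics whose time marginals satisfy
$$U(\mu_t)\ge(1-t)U(\mu_0)+tU(\mu_1),\qquad t\in[0,1].$$

**(P3)** [ADG] Let $m^+(F)=\liminf_{t\downarrow0}(m(F^t)-m(F))/t$. If $m(E)<\infty$, then
$$\operatorname{Per}(E)=\inf\{\liminf_j m^+(F_j):\ m(F_j\triangle E)\to0\}.$$
In particular $\operatorname{Per}\le m^+$, so our estimates also hold for the deficit defined with $m^+$.

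**(P4)** [Ek] Let $J$ be continuous and bounded below on a complete metric space with distance $D$. Suppose $J(u_0)\le\inf J+\lambda\varepsilon$, where $\lambda,\varepsilon>0$. Then there is $u$ with $J(u)\le J(u_0)$, $D(u,u_0)\le\varepsilon$, and $J(w)\ge J(u)-\lambda D(u,w)$ for all $w$.

**Lemma 2.1.** *Let $\mu_0,\mu_1$ be compactly supported probabilities with $\alpha_i\mu_i\le m$, where $\alpha_i\ge0$. There is an optimal plan $\Pi$ between them such that, for every $t\in[0,1]$ and every Borel set $Z$ on which $\mu_t$ is concentrated,*
$$m(Z)^{1/N}\ge U(\mu_t)\ge(1-t)\alpha_0^{1/N}+t\alpha_1^{1/N}.$$

*Proof.* The first inequality is Hölder's. If both $\alpha_i>0$, the second follows from (P2), because $U(\mu_i)\ge\alpha_i^{1/N}$. If $\alpha_i=0$, approximate $\mu_i$ weakly by absolutely continuous measures with uniformly bounded supports. The resulting plans subconverge to an optimal plan, and upper semicontinuity preserves the inequality. ∎

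**Lemma 2.2** ([BK]). *If $m(F)>0$ and $t>0$, then $m(F^t)^{1/N}\ge m(F)^{1/N}+\theta^{1/N}t$.*

*Proof.* We may assume $F$ is compact. Fix $x\in F$. Apply Lemma 2.1 to the normalized restrictions of $m$ to $F$ and $B_R(x)$, at time $\tau=t/(R+\operatorname{diam}F+1)$. The measure $\mu_\tau$ is concentrated on $F^t$. Let $R\to\infty$. ∎

## 3. Level sets of a Lipschitz function

For a 1-Lipschitz function $v:X\to\mathbb R$, write
$$x\preceq y\iff v(y)-v(x)=d(x,y).$$
This is a closed partial order. If $x\preceq y$, every geodesic from $x$ to $y$ is a chain along which $v$ increases at unit speed. For compact $S$, define the closed sets
$$S^\downarrow=\{x:\ x\preceq y\text{ for some }y\in S\},\qquad S^\uparrow=\{y:\ x\preceq y\text{ for some }x\in S\}.$$
Replacing $v$ by $-v$ reverses the order.

In this section $v$ is also *proper*, meaning that preimages of compact sets are compact. Put $\Sigma_s=\{v=s\}$. Disintegrate $m$ with respect to $v$ and discard the singular part of $v_\#m$. This gives a Borel set $\Omega\subset\mathbb R$ of full Lebesgue measure and a Borel family of finite measures $m_s$ on $\Sigma_s$ with
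$$m|_{v^{-1}(\Omega)}=\int m_s\,ds.$$

### 3.1. Brunn–Minkowski for level sets

Let $a<b<c$ and write $b=(1-\tau)a+\tau c$. Consider compact sets $K_0\subset\Sigma_a$ and $K_1\subset\Sigma_c$, numbers $\alpha_0,\alpha_1\ge0$, and a finite measure $\pi$ on $\{(x,y)\in K_0\times K_1:x\preceq y\}$ whose marginals satisfy $\alpha_0\pi_0\le m_a$ and $\alpha_1\pi_1\le m_c$. We call the triple $(a,b,c)$ **good** if, for all such data,
$$m_b(K_0^\uparrow\cap K_1^\downarrow)\ge\big((1-\tau)\alpha_0^{1/n}+\tau\alpha_1^{1/n}\big)^n\,|\pi|.\tag{3.1}$$

**Proposition 3.1.** *Lebesgue-almost every triple $a<b<c$ is good.*

The idea of transporting monotonically between slabs and then optimizing their thicknesses comes from [Ca, CMo].

*Proof.* By homogeneity it suffices to consider $|\pi|=1$. A failure of (3.1) persists if the positive $\alpha_i$ are slightly decreased. So fix rational $\alpha_0,\alpha_1\ge0$ and $\lambda>0$. Let $\mathcal B$ be the set of tuples $(\tau,a,c,K_0,K_1,\pi)$ as above with $|\pi|=1$ and
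$$m_b(K_0^\uparrow\cap K_1^\downarrow)\le\lambda<\big((1-\tau)\alpha_0^{1/n}+\tau\alpha_1^{1/n}\big)^n.\tag{3.2}$$
We must show that the projection $W$ of $\mathcal B$ to the variables $(\tau,a,c)$ is null.

Give compact sets the Hausdorff topology and measures the weak topology. Then $\mathcal B$ is Borel. Indeed, the support conditions are closed, the inequalities between measures can be tested on a countable generating algebra, and $\{(K_0,K_1,z):z\in K_0^\uparrow\cap K_1^\downarrow\}$ is closed. So $W$ is analytic, and hence Lebesgue measurable.

Suppose $W$ is not null. Fix $\tau$ for which the section $W_\tau$ has positive area, and let $p_0,p_1>0$ be arbitrary. By Fubini, some line
$$(a(s),c(s))=(a_0+p_0s,\ c_0+p_1s)$$
meets $W_\tau$ in a set of positive length. The corresponding function $b(s)$ has slope $p=(1-\tau)p_0+\tau p_1$. By the Jankov–von Neumann selection theorem [Ke, 18.1] and Lusin's theorem, there are a compact set $I$ of length $|I|>0$ with $b(I)\subset\Omega$, and a continuous choice of data $(K_0^s,K_1^s,\pi^s)$ satisfying (3.2) for $s\in I$.

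Put $\mu_i=|I|^{-1}\int_I\pi_i^s\,ds$. Then $\alpha_ip_i|I|\,\mu_i\le m$. The increasing map $a(s)\mapsto c(s)$ induces the unique quadratic-optimal coupling of $v_\#\mu_0$ and $v_\#\mu_1$. Thus every coupling $\omega$ of $\mu_0,\mu_1$ satisfies
$$\int d(x,y)^2d\omega\ge\int|v(y)-v(x)|^2d\omega\ge\frac1{|I|}\int_I(c(s)-a(s))^2ds .$$
The coupling $|I|^{-1}\int_I\pi^s ds$ gives equality throughout, so every optimal coupling does too.

Hence, for any optimal plan, almost every geodesic $\gamma$ satisfies $\gamma_0\preceq\gamma_1$ and $(v(\gamma_0),v(\gamma_1))=(a(s),c(s))$ for some $s\in I$. Since $a(\cdot)$ and $c(\cdot)$ are injective, we also have $\gamma_i\in K_i^s$. So $\mu_\tau$ is concentrated on the compact set
$$Z=\bigcup_{s\in I}\Sigma_{b(s)}\cap(K_0^s)^\uparrow\cap(K_1^s)^\downarrow,$$
and $m(Z)\le\lambda p|I|$. Lemma 2.1 gives
$$(\lambda p)^{1/N}\ge(1-\tau)(\alpha_0p_0)^{1/N}+\tau(\alpha_1p_1)^{1/N}.$$
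Letting $p_i\to\alpha_i^{1/n}$ contradicts the strict inequality in (3.2). ∎

### 3.2. Projecting one level onto another

Let $Y,Z$ be compact metric spaces with finite measures $\nu,\sigma$, and let $\Gamma\subset Y\times Z$ be closed. Write $\Gamma(S)\subset Z$ for the set of points related to some point of $S\subset Y$. The next lemma is a form of Strassen's theorem [Str].

**Lemma 3.2.** *There is a measure $\pi$ on $\Gamma$, with marginals at most $\nu$ and $\sigma$, such that*
$$|\pi|\ge\inf\{\nu(Y\setminus S)+\sigma(\Gamma(S)):\ S\subset Y\text{ compact}\}.$$
*In particular, if $\nu(S)\le M\sigma(\Gamma(S))$ for all compact $S$, then some measure on $\Gamma$ has first marginal $\nu$ and second marginal at most $M\sigma$.*

*Proof.* Partition $Y$ and $Z$ into finitely many Borel cells of diameter less than $1/j$. Join two cells if their product meets $\Gamma$, and give each cell its measure as capacity. The finite max-flow min-cut theorem gives a flow of value $\nu(Y\setminus Y')+\sigma(Z')$, where $Y',Z'$ are unions of cells and $Z'\supset\Gamma(Y')$. By inner regularity, this value is at least the stated infimum.

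Spread the flow on each edge as a multiple of $\nu\otimes\sigma$ on the product of the two cells. A weak limit as $j\to\infty$ is the required measure. For the last assertion, replace $\sigma$ by $M\sigma$. ∎

Such projections need not be unique. We select one of least $L^2$ norm, as in the discrete theory of Fujishige [Fu].

**Lemma 3.3.** *Suppose $\nu(S)\le M\sigma(\Gamma(S))$ for all compact $S$. Then there is a measure $\pi$ on $\Gamma$ with marginals $\nu$ and $f\sigma$, where $0\le f\le M$, that has the following property. For all $p,\zeta>0$ there is a compact $S\subset Y$ with*
$$\pi\big((Y\setminus S)\times\{f>p\}\big)+\sigma\big(\Gamma(S)\cap\{f\le p\}\big)<\zeta.\tag{3.3}$$

We call such an $f$ a **minimal projection** of $\nu$.

*Proof.* Consider the densities $0\le f\le M$ for which some measure on $\Gamma$ has marginals $\nu$ and $f\sigma$. They form a convex subset of $L^2(\sigma)$. It is nonempty by Lemma 3.2, and closed by weak compactness of the measures. Choose $f$ of least norm, and a corresponding $\pi$.

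Suppose that for some $p,\zeta$ no compact set satisfies (3.3). Let $\nu_p$ be the first marginal of $\pi|_{Y\times\{f>p\}}$. Apply Lemma 3.2 to $\nu_p$ and $\sigma|_{\{f\le p\}}$. We get a nonzero measure $\pi'$ on $\Gamma$ with marginals $\phi\nu_p$ and $g'\sigma$, where $0\le\phi\le1$ and $0\le g'\le\mathbf 1_{\{f\le p\}}$. In particular $\nu_p\ne0$, so $p<M$.

The measure $\pi''=\phi(y)\mathbf 1_{\{f(z)>p\}}\pi\le\pi$ has marginals $\phi\nu_p$ and $g''\sigma$, where $g''$ vanishes on $\{f\le p\}$. For small $t>0$, the measure $\pi+t(\pi'-\pi'')$ is admissible, with density $f+t(g'-g'')$. But
$$\int fg'\,d\sigma\le p|\pi'|=p|\pi''|<\int fg''\,d\sigma .$$
So this density has smaller norm than $f$ for small $t$, a contradiction. ∎

Minimal projections satisfy pointwise the concavity inequality that holds along needles in the non-branching theory.

**Lemma 3.4.** *Let $(a,b,c)$ be good. Let $f_a,f_c$ be minimal projections of $m_a,m_c$ onto $(\Sigma_b,m_b)$, along the relations given by $\preceq$. Then*
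$$(c-b)f_a^{1/n}+(b-a)f_c^{1/n}\le c-a\qquad m_b\text{-a.e. on }\{f_af_c>0\}.$$

*Proof.* Let $\pi^a,\pi^c$ be the associated measures. Take $p,q>0$ such that $W=\{f_a>p,\ f_c>q\}$ has measure $w=m_b(W)>0$. It suffices to prove $(1-\tau)p^{1/n}+\tau q^{1/n}\le1$, and then to let $p,q$ range over the rationals.

Weight $\pi^a$ and $\pi^c$ by the functions $\mathbf 1_W/f_a$ and $\mathbf 1_W/f_c$ of the $\Sigma_b$-variable. Both weighted measures have $\Sigma_b$-marginal $m_b|_W$. Glue them along this marginal and forget the middle point. This gives a measure $\omega$ of mass $w$ on $\{x\preceq y\}\subset\Sigma_a\times\Sigma_c$, with $p\,\omega_0\le m_a$ and $q\,\omega_1\le m_c$.

Choose $K_0\subset\Sigma_a$ and $K_1\subset\Sigma_c$ by (3.3), with thresholds $p$ and $q$ respectively. Then
$$\omega(K_0\times K_1)\ge w-\zeta/p-\zeta/q,\qquad m_b(K_0^\uparrow\cap K_1^\downarrow)\le w+2\zeta .$$
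Apply (3.1) to $\omega|_{K_0\times K_1}$ and let $\zeta\to0$. ∎

## 4. A Heintze–Karcher inequality

Fix $0<h\le1/10$, and put $\eta=h^3$ and $L=h+\eta$. Let $v$ be 1-Lipschitz and let $|\kappa|\le2$.

We call $v$ **$\kappa$-balanced** if, for every compact $S\subset X$,
$$m\big(S^\downarrow\cap\{h\le v<L\}\big)\le(1+2h\kappa)^n\,m\big(S^\downarrow\cap\{-L\le v<-h\}\big).\tag{4.1}$$
This is a weak form of the statement that $\{v=0\}$ has mean curvature at most $n\kappa$. It plays the role of the mass balance along needles in [Kl, CMo].

We call $v$ **rooted** if for every $y$ with $v(y)>h$ there is $x\preceq y$ with $v(x)=-h$.

**Lemma 4.1.**

(a) *If $v$ is $\kappa$-balanced and $h<v(y)<L$, then there is $x\preceq y$ with $v(x)=-h$.*

(b) *If $v$ is proper and rooted, then $\psi=v_\#m$ satisfies*
$$\psi\big(-h+\tau(I+h)\big)\ge\tau^N\psi(I)$$
*for all Borel $I\subset(h,\infty)$ and $\tau\in(0,1)$. Moreover, $\psi$ is absolutely continuous on $(h,\infty)$.*

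*Proof.* (a) For $S=\overline B_{1/j}(y)$, the left side of (4.1) is positive. So there are $x_j\preceq y_j$ with $y_j\to y$ and $v(x_j)<-h$. Moving $x_j$ along a geodesic towards $y_j$, we may assume $v(x_j)=-h$. The $x_j$ are bounded, and any limit point works.

(b) We may assume that $I$ is compact and $\psi(I)>0$. Let $\mu_1$ be the normalized restriction of $m$ to $v^{-1}(I)$. Let $\mu_0$ be its image under a Borel choice of predecessor in $\Sigma_{-h}$. Such a choice exists because the order is closed and $\Sigma_{-h}$ is compact.

Every coupling of $\mu_0,\mu_1$ has $d(x,y)\ge v(y)+h$, and the chosen one has equality. So every optimal coupling is concentrated on $\{x\preceq y\}$. Lemma 2.1, with $\alpha_0=0$ and $\alpha_1=\psi(I)$, gives the inequality.

If $I$ is Lebesgue-null, then for each $s$ the set of $\tau\in(0,1)$ with $s+h\in\tau(I+h)$ is null. Integrating the inequality in $\tau$ and using Fubini gives $\psi(I)=0$. ∎

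**Proposition 4.2.** *Let $v$ be proper and $\kappa$-balanced, and suppose that $v$ and $-v$ are both rooted. Put $\kappa'=\kappa+4h$. Then for almost every $(b,c)$ with $|b|<h-\eta$ and $c>2h$,*
$$m_c(S)\le\big(1+\kappa'(c-b)\big)_+^n\,m_b(S^\downarrow)\qquad\text{for all compact }S\subset\Sigma_c .$$

*Proof.* By Proposition 3.1 and Fubini, for almost every $(b,c)$ we can choose $s_0\in(-h,-h+\eta)$ and $s_1\in(L,L+\eta)$ so that the following triples are good:

- $(s_0,b,c)$ and $(s_0,s_1,c)$;
- $(s_0,s,s_1)$ for almost every $s\in(h,L)$;
- $(s,s_0,s_1)$ for almost every $s\in(-L,-h)$.

*Step 1: from $s_1$ to $s_0$.* Let $S\subset\Sigma_{s_1}$ be compact. Couple $m_{s_1}|_S$ with a Borel choice of predecessors in $\Sigma_{s_0}$. Then (3.1) with $(\alpha_0,\alpha_1)=(0,1)$ gives
$$m_s(S^\downarrow)\ge\Big(\frac{h-s_0}{s_1-s_0}\Big)^nm_{s_1}(S)\qquad\text{for a.e. }s\in(h,L).$$
Next couple $m_s|_{S^\downarrow}$ with a Borel choice of successors in $S$. Then (3.1) with $(\alpha_0,\alpha_1)=(1,0)$ gives
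$$m_s(S^\downarrow)\le\Big(\frac{s_1+L}{s_1-s_0}\Big)^nm_{s_0}(S^\downarrow)\qquad\text{for a.e. }s\in(-L,-h).$$
By Lemma 4.1(b) for $\pm v$, we have $m=\int m_s\,ds$ on $\{|v|>h\}$. Integrate both bounds and use (4.1) to get
$$m_{s_1}(S)^{1/n}\le(1+2h\kappa)\frac{s_1+L}{h-s_0}\,m_{s_0}(S^\downarrow)^{1/n}.$$
Here $\frac{s_1+L}{h-s_0}\le\frac{2h+3\eta}{2h-\eta}\le1+3h^2$, and $2h<s_1-s_0<2h+2\eta$. Also
$$(1+2h\kappa)(1+3h^2)\le1+2h\kappa+8h^2-4h^3\le1+\kappa'(s_1-s_0).$$
Therefore
$$m_{s_1}(S)^{1/n}\le\big(1+\kappa'(s_1-s_0)\big)\,m_{s_0}(S^\downarrow)^{1/n}.\tag{4.2}$$

*Step 2: from $c$ to $b$.* We may assume $m_c\neq0$. For $s\in\{s_0,b,s_1\}$, define the finite number
$$k(s)=\inf\Big\{\big(m_s(S^\downarrow)/m_c(S)\big)^{1/n}:\ S\subset\Sigma_c\text{ compact},\ m_c(S)>0\Big\}.$$
Applying (4.2) to $S^\downarrow\cap\Sigma_{s_1}$ gives
$$k(s_1)\le(1+\kappa'(s_1-s_0))\,k(s_0).\tag{4.3}$$

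For compact $S\subset\Sigma_c$, there is a measure $\pi$ on $\{x\preceq y\}\subset\Sigma_{s_0}\times S$ with $\pi_1=m_c|_S$ and $k(s_0)^n\pi_0\le m_{s_0}$. This follows from Lemma 3.2 if $k(s_0)>0$, and from rootedness if $k(s_0)=0$. So (3.1) yields
$$k(s)\ge\frac{c-s}{c-s_0}\,k(s_0)+\frac{s-s_0}{c-s_0},\qquad s\in\{b,s_1\}.\tag{4.4}$$
Combining (4.3) with (4.4) for $s=s_1$ gives $(1+\kappa'(c-s_0))\,k(s_0)\ge1$. In particular $1+\kappa'(c-s_0)>0$. Now (4.4) for $s=b$ gives
$$k(b)\ge\frac{1+\kappa'(b-s_0)}{1+\kappa'(c-s_0)}\ge\frac1{1+\kappa'(c-b)} .$$
The last step uses $(1+\kappa'x)(1+\kappa'y)\ge1+\kappa'(x+y)$ for $x,y\ge0$. ∎

## 5. Replacing the set by a balanced function

**Proposition 5.1.** *Suppose $\theta=m(E)=1$ and $\delta(E)<\varepsilon^2$, where $0<\varepsilon\le\varepsilon_0(N)$. Then there are $h\in(0,\varepsilon^2]$, a number $R=1+O(\varepsilon)$, and a 1-Lipschitz function $u$ with compact sublevel sets, such that:*

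(a) *$u$ is $(1+C\varepsilon)$-balanced, $-u$ is $(-1+C\varepsilon)$-balanced, and both are rooted;*

(b) *$m(\{u<-h\})\ge R^N$ and $m(\{|u|\le h\})\le2h\,(NR^n+C\varepsilon^2)$;*

(c) *$m(\{u<-2h\}\setminus E)\le3\varepsilon$.*

*Proof. Step 1: Ekeland's principle.* We have $\operatorname{Per}(E)<N(1+\varepsilon^2)$, and $L/h\to1$ as $h\to0$. So (P3) and the concavity of $t^{1/N}$ give a Borel set $F$ and $h\in(0,\varepsilon^2]$ with
$$m(F\triangle E)\le\varepsilon,\qquad m(F^{2L}\setminus F)\le\varepsilon,\qquad m(F^{2L})^{1/N}-m(F)^{1/N}\le2h(1+\varepsilon^2).$$

Let $\chi_+$ equal $1$ on $(-\infty,h]$ and $0$ on $[L,\infty)$. Let $\chi_-$ equal $1$ on $(-\infty,-L]$ and $0$ on $[-h,\infty)$. Extend both affinely across the remaining interval, which has length $\eta$. For 1-Lipschitz functions $w$ with $\chi_+(w)\in L^1(m)$, set
$$V_\pm(w)=\int\chi_\pm(w)\,dm,\qquad J(w)=V_+(w)^{1/N}-V_-(w)^{1/N},$$
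$$D(w,w')=\|\chi_+(w)-\chi_+(w')\|_{L^1}+\|\chi_-(w)-\chi_-(w')\|_{L^1}.$$
Identify functions at $D$-distance zero. The resulting metric space is complete: truncation to $[-L,L]$ does not change $\chi_\pm(w)$, and Arzelà–Ascoli applied to the truncations of a Cauchy sequence identifies its limit. The functional $J$ is continuous.

Let $u_0=d(\cdot,F)-L$. Then $\mathbf 1_F\le\chi_-(u_0)\le\chi_+(u_0)\le\mathbf 1_{F^{2L}}$. Hence
$$J(u_0)\le2h(1+\varepsilon^2),\qquad\|\chi_-(u_0)-\mathbf 1_E\|_{L^1}\le2\varepsilon.$$
On the closed ball $\{D(\cdot,u_0)\le1/2\}$ we have $0<V_-(w)\le m(\{w<-h\})$ and $V_+(w)\ge m(\{w<h\})$. Since $\{w<-h\}^{2h}\subset\{w<h\}$, Lemma 2.2 gives $J\ge2h$ on this ball.

By (P4), there is $u$ with $D(u,u_0)\le\varepsilon$, $J(u)\le J(u_0)$, and
$$J(w)\ge J(u)-2h\varepsilon\,D(u,w)\quad\text{whenever }D(w,u_0)\le1/2.\tag{5.1}$$
Put $R_\pm=V_\pm(u)^{1/N}$ and $R=R_-$. Then
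$$\|\chi_-(u)-\mathbf 1_E\|_{L^1}\le3\varepsilon,\qquad 2h\le R_+-R_-\le2h(1+\varepsilon^2).\tag{5.2}$$
This gives $R=1+O(\varepsilon)$ and (c). It also gives (b), because $m(\{u<-h\})\ge V_-(u)$ and
$$m(\{|u|\le h\})\le R_+^N-R_-^N\le NR_+^n(R_+-R_-).$$
These conclusions, and the next step, hold for every representative of the class of $u$.

*Step 2: first variation.* Let $S$ be compact and nonempty, and use the order defined by $u$. The function
$$w(x)=\max_{y\in S}\,(u(y)-d(x,y))$$
is 1-Lipschitz and satisfies $w\le u$ and $\{w=u\}=S^\downarrow$. Put $u_t=\max\{u,w+t\}$. Then $0\le(u_t-u)/t\le1$, and this quotient tends to $\mathbf 1_{S^\downarrow}$ as $t\downarrow0$. For $t\le1$, the functions $\chi_\pm(u_t)$ and $\chi_\pm(u)$ agree outside a fixed bounded set. Let
$$p=m(S^\downarrow\cap\{h\le u<L\}),\qquad q=m(S^\downarrow\cap\{-L\le u<-h\}).$$
By dominated convergence, the right derivatives at $t=0$ of $V_+(u_t)$, $V_-(u_t)$ and $D(u,u_t)$ are $-p/\eta$, $-q/\eta$ and $(p+q)/\eta$. So (5.1) gives
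$$p\,(R_+^{-n}-2Nh\varepsilon)\le q\,(R_-^{-n}+2Nh\varepsilon).$$
By (5.2), $R_+/R_-=1+2h(1+O(\varepsilon))$. Thus $p\le(1+2h(1+C\varepsilon))^nq$, which says that $u$ is $(1+C\varepsilon)$-balanced.

For the opposite variation, take $w(y)=\min_{x\in S}(u(x)+d(x,y))$ and $u_t=\min\{u,w-t\}$. Now $w\ge u$ and $\{w=u\}=S^\uparrow$. With
$$p'=m(S^\uparrow\cap\{h<u\le L\}),\qquad q'=m(S^\uparrow\cap\{-L<u\le-h\}),$$
the same argument gives
$$q'\,(R_-^{-n}-2Nh\varepsilon)\le p'\,(R_+^{-n}+2Nh\varepsilon).$$
Since $R_-/R_+=1-2h(1+O(\varepsilon))$, the function $-u$ is $(-1+C\varepsilon)$-balanced.

*Step 3: choice of representative.* If $u(x)\le h$, then $\chi_+(u)\ge1/2$ on $B_{\eta/2}(x)$, a ball of measure at least $(\eta/2)^N$. Since $\chi_+(u)$ is integrable, $\{u\le h\}$ is bounded. By Lemma 4.1(a), $\{u<L\}$ is bounded too. It is nonempty by (b). The set $\{u>-L\}$ is nonempty because $X$ is unbounded.

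Keep $u$ unchanged on $\{|u|<L\}$, and replace it by
$$L+d(\cdot,\{u<L\})\ \text{ on }\{u\ge L\},\qquad -L-d(\cdot,\{u>-L\})\ \text{ on }\{u\le-L\}.$$
The new function is 1-Lipschitz on each of the closed sets $\{u\ge L\}$, $\{u\le-L\}$ and $\overline{\{|u|<L\}}$. These cover the geodesic space $X$, so it is 1-Lipschitz on $X$. It represents the same class and has compact sublevel sets. We again call it $u$.

If $h<u(y)<L$, Lemma 4.1(a) gives a predecessor of $y$ at level $-h$. If $u(y)\ge L$, let $z$ be a point of $\overline{\{u<L\}}$ nearest to $y$. Then $u(z)=L$ and $z\preceq y$. Moreover, $z$ is a limit of points of $\{h<u<L\}$, so by compactness it has a predecessor at level $-h$. Thus $u$ is rooted. The same argument applies to $-u$. ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem A

Rescale $d$ and $m$ so that $\theta=m(E)=\rho=1$. Let $\delta(E)<\varepsilon^2$ with $\varepsilon\le\varepsilon_0(N)$, and take $u,h,R$ from Proposition 5.1. Use the notation of §3 for $u$, and put $A(s)=|m_s|$. By Lemma 4.1(b), $u_\#m=A(s)\,ds$ on $\{|s|>h\}$.

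*Step 1: choice of levels.* Apply Proposition 4.2 to $u$ and to $-u$. With $\kappa_\pm=1\pm C_1\varepsilon$ for a suitable $C_1(N)$, we obtain
$$\begin{aligned}m_c(S)&\le(1+\kappa_+(c-b))^n\,m_b(S^\downarrow)&&\text{for compact }S\subset\Sigma_c,\\ m_a(S)&\le(1-\kappa_-(b-a))_+^n\,m_b(S^\uparrow)&&\text{for compact }S\subset\Sigma_a,\end{aligned}\tag{6.1}$$
for almost every $(a,b,c)$ with $a<-2h$, $|b|<h-\eta$ and $c>2h$.

By Proposition 5.1(b), a set of such $b$ of positive measure satisfies
$$A(b)\le NR^n+C\varepsilon^2.\tag{6.2}$$
Fix one for which, for almost every $(a,c)$, (6.1) holds and $(a,b,c)$ is good.

Let $o$ be a minimum point of $u$. For large $t$, (P1) gives $m(\{u<t\})\ge(t-u(o))^N$. Hence the set of $c$ satisfying
$$c-b\ge\varepsilon^{-2},\qquad A(c)\ge N(1-\varepsilon^2)(c-b)^n\tag{6.3}$$
has positive measure. Fix such a $c$ for which, for almost every $a<-2h$, (6.1) holds and $(a,b,c)$ is good.

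*Step 2: one curvature function controls both sides.* Let $f_c$ be a minimal projection of $m_c$ onto $\Sigma_b$, with the bound supplied by (6.1). On $\Sigma_b$ define
$$\kappa=\max\Big\{\kappa_-,\ \frac{f_c^{1/n}-1}{c-b}\Big\}\in[\kappa_-,\kappa_+].$$
Then $A(c)=\int f_c\,dm_b\le\int(1+\kappa(c-b))^ndm_b$. With (6.2) and (6.3), this gives
$$\int\kappa^n\,dm_b\ge N-C\varepsilon^2.\tag{6.4}$$

For almost every $a<-2h$, let $f_a$ be a minimal projection of $m_a$, again with the bound supplied by (6.1). We claim that $f_a\le(1-\kappa(b-a))_+^n$ holds $m_b$-almost everywhere. Where $\kappa=\kappa_-$, this is the bound just mentioned. Elsewhere $f_c^{1/n}=1+\kappa(c-b)>0$, and the claim follows from Lemma 3.4. Integrating,
$$A(a)\le\int\big(1-\kappa(b-a)\big)_+^n\,dm_b\qquad\text{for a.e. }a<-2h.\tag{6.5}$$

*Step 3: cancellation of the first-order error.* The function $\lambda^{-1}+\lambda^n/n$ has value $N/n$ and derivative $0$ at $\lambda=1$. Since $R\kappa=1+O(\varepsilon)$, it follows that
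$$\frac1{R\kappa}\le\frac Nn-\frac{R^n\kappa^n}{n}+C\varepsilon^2 .$$
Integrate, and use (6.2) and (6.4):
$$\int\frac{dm_b}{N\kappa}\le\frac RN\Big(\frac{N^2R^n}{n}-\frac{NR^n}{n}\Big)+C\varepsilon^2=R^N+C\varepsilon^2.\tag{6.6}$$

*Step 4: the inradius.* Lemma 4.1(b) for $-u$, with $I=(h,2h]$ and $\tau=1/2$, gives
$$m(\{-2h\le u<-h\})\le2^Nm(\{|u|\le h\})\le C\varepsilon^2.$$
Hence $m(\{u<-2h\})\ge R^N-C\varepsilon^2>0$. Put $r=b-u(o)>0$. By (6.5) and (6.6),
$$\begin{aligned}R^N-C\varepsilon^2\le\int_{u(o)}^{-2h}A(a)\,da&\le\int\frac{1-(1-\kappa r)_+^N}{N\kappa}\,dm_b\\&\le\big(1-(1-\kappa_+r)_+^N\big)(R^N+C\varepsilon^2).\end{aligned}$$
Thus $(1-\kappa_+r)_+^N\le C\varepsilon^2$. As $2\beta=\min\{1,2/N\}$, we conclude that
$$r\ge1-C\varepsilon^{2\beta}.\tag{6.7}$$

*Step 5: conclusion.* Choose $r_1=1-C_2\varepsilon^{2\beta}$ with $1/2\le r_1\le r-3h$. Since $u$ is 1-Lipschitz, $B_{r_1}(o)\subset\{u<-2h\}$. Proposition 5.1(c) gives
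$$m(B_{r_1}(o)\setminus E)\le3\varepsilon,\qquad m(B_{r_1}(o))\le1+3\varepsilon.$$
By (P1),
$$s^N\le m(B_s(o))\le(1+C\varepsilon^{2\beta})s^N\qquad\text{for }s\ge r_1.\tag{6.8}$$
In particular $m(B_1(o)\setminus B_{r_1}(o))\le C\varepsilon^{2\beta}$. Since $m(B_1(o))\ge m(E)$, we get
$$m(E\triangle B_1(o))\le2\,m(B_1(o)\setminus E)\le C\varepsilon^{2\beta}.\tag{6.9}$$
For $s\le r_1$ we have $B_s(o)\subset\{u<u(o)+s\}$ and $u(o)+s<-2h$. So (6.5), (6.2) and (6.7) give
$$m(B_s(o))\le\frac{A(b)}{N\kappa_-}\big(1-\kappa_-(r-s)\big)_+^N\le(s+C\varepsilon^{2\beta})^N.\tag{6.10}$$

If $0<\delta(E)\le\delta_0:=\varepsilon_0^2/2$, take $\varepsilon^2=2\delta(E)$. Then (6.8)–(6.10) and (P1) give (1.1) and (1.2).

If $\delta(E)=0$, take $\varepsilon_j\to0$, with corresponding points $o_j$. These points stay bounded, because $m(E\cap B_1(o_j))\to1=m(E)$. Let $o$ be a limit point. For each $\zeta>0$ we have $B_s(o)\subset B_{s+\zeta}(o_j)$ for infinitely many $j$. Hence $m(B_s(o))=s^N$ for all $s$, and $m(B_s(o)\setminus E)=0$ for $s<1$. So $E=B_1(o)$ up to a null set. ∎

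### Proof of Theorem B

Normalize $\theta=1$. The "only if" part is Theorem A with $\delta=0$. Conversely, the stated conditions give $\operatorname{Per}(E)\le m^+(B_\rho(o))\le N\rho^{N-1}$, so $\delta(E)=0$.

*Uniqueness.* Suppose also $E=B_\rho(o')$ up to a null set, with $o'\ne o$. Take $0<r<\min\{\rho,d(o,o')/2\}$ and $F=B_r(o)\cup B_r(o')$. Then $m(F)\ge2r^N$, while $m(F^{\rho-r})\le m(E)=\rho^N$. Lemma 2.2 gives $\rho\ge2^{1/N}r+\rho-r$, which is false.

*The formula (1.3).* Fix $R>0$. Let $\Pi$ be the plan of Lemma 2.1 from the Dirac mass at $o$ to $R^{-N}m|_{B_R(o)}$. For $0<t\le1$, the measure $\mu_t$ is concentrated on $B_{tR}(o)$, and
$$U(\mu_t)\ge tR=m(B_{tR}(o))^{1/N}.$$
Equality in Hölder's inequality forces $\mu_t=(tR)^{-N}m|_{B_{tR}(o)}$.

Write $|x|=d(o,x)$, and let $\ell(\gamma)=|\gamma_t|/t$ be the length of $\gamma$. Condition $\Pi$ on $\{\ell>R/2\}$, an event of probability $1-2^{-N}$. Reparametrize each geodesic by arclength, and keep it constant after its endpoint. Call the resulting probability measure $\mathfrak q_R$. For $\phi\in C_c(B_{R/2}(o))$,
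$$\begin{aligned}(1-2^{-N})\int\!\!\int_0^{R/2}\phi(\gamma(s))Ns^{N-1}ds\,d\mathfrak q_R&=\int_0^1\!\!\int_{\{\ell>R/2\}}\phi(\gamma_t)\,\ell^N\,d\Pi\ Nt^{N-1}dt\\&=\int\phi(x)\frac{|x|^N}{R^N}\int_{|x|/R}^{2|x|/R}Nt^{-N-1}dt\ dm(x)\\&=(1-2^{-N})\int\phi\,dm .\end{aligned}$$
The 1-Lipschitz curves $[0,\infty)\to X$ starting at $o$ form a compact space under locally uniform convergence. Any weak limit $\mathfrak q$ of $\mathfrak q_R$ as $R\to\infty$ is concentrated on rays and satisfies (1.3). ∎

## 7. Proof of Theorem C

The examples are cones whose tip has been rounded off. Balls about the missing vertex are almost optimal, but their centre no longer belongs to the space.

Mollify the function equal to $1+t^2/4$ for $|t|\le2$ and to $|t|$ otherwise. This gives a smooth even convex function $g\ge\max\{1,|t|\}$. It is strictly increasing on $[0,\infty)$, quadratic near $0$, and equal to $|t|$ for $|t|\ge3$.

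For an integer $2\le k\le N$, write $x=(x',x_k)\in\mathbb R^k$ and set
$$\mathcal C=\{x_k\ge|x'|\},\qquad K=\{x_k\ge g(|x'|)\}\subset\mathcal C,\qquad\mu=x_k^{N-k}\,dx|_{\mathcal C}.$$
Denote Euclidean balls by $\mathbb B_s(p)$, and put $\mathbb B_s=\mathbb B_s(0)$. Note that $\mathcal C\setminus K\subset\mathbb B_5$.

**Lemma 7.1.** *There is $c>0$ such that, for all large $R$, all $p\in K$ and all $s\ge0$,*
$$\mu\big(K\cap(\mathbb B_R\triangle\mathbb B_s(p))\big)\ge cR^{N-1}.$$

*Proof.* For $p\in\mathcal C$ let $G(p,s)=\mu(\mathbb B_1\triangle\mathbb B_s(p))$. We claim that $G(p,s)\ge c\min\{1,|p|\}$.

Translation by $p$ maps $\mathcal C$ into itself and does not decrease the weight. So $\mu(\mathbb B_s(p))\ge s^N\mu(\mathbb B_1)$. Hence $G\le\mu(\mathbb B_1)/2$ forces $s\le2$ and $|p|\le3$. The function $G$ is continuous and vanishes only at $(0,1)$. It therefore suffices to prove the claim near $(0,1)$.

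There, the radial function of $\mathbb B_s(p)$ is $s+p\cdot\omega+O(|p|^2)$. The functions $1,\omega_1,\dots,\omega_k$ are linearly independent on $\mathcal C\cap S^{k-1}$, so
$$G(p,s)\ge c\int_{\mathcal C\cap S^{k-1}}|s-1+p\cdot\omega|\,d\omega-C|p|^2\ge c'|p| .$$
This proves the claim.

Points of $K$ satisfy $|p|\ge1$. Thus the quantity in the lemma is at least $R^NG(p/R,s/R)-\mu(\mathcal C\setminus K)\ge cR^{N-1}-C$. ∎

**Real $N\ge2$.** Take $k=2$. The set $K$ is convex, and its weight is the $(N-2)$-th power of a positive linear function. So $(K,|\cdot|,\mu|_K)$ is a $\mathsf{CD}(0,N)$ space, with $\theta=\mu(\mathbb B_1)$. For $R>5$, the set $E_R=K\cap\mathbb B_R$ has measure $\theta R^N-\mu(\mathcal C\setminus K)$ and perimeter at most $N\theta R^{N-1}$. Hence, for large $R$, we have $\delta(E_R)\le CR^{-N}$, while Lemma 7.1 gives $\operatorname{Asym}(E_R)\ge c/R$.

**Integer $N\ge2$.** Take $k=N$, so that $\mu$ is Lebesgue measure on $\mathcal C$. For $j\ge1$ let
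$$M_j=\Big\{(x,z)\in\mathbb R^N\times\mathbb R:\ x_N=g\big(\sqrt{|x'|^2+j^2z^2}\big)\Big\}.$$
This is the graph of a smooth convex function of $(x',z)$. It is therefore a complete $N$-manifold with nonnegative sectional curvature.

Outside the ball $\mathbb B_5\subset\mathbb R^{N+1}$, it coincides with the cone $\mathcal C_j=\{x_N=\sqrt{|x'|^2+j^2z^2}\}$. Its volume growth constant is thus $\theta_j=\mathcal H^N(\mathcal C_j\cap\mathbb B_1)$. The area of a convex hypersurface inside a ball is at most the area of the bounding sphere. Also, the projection of $\mathcal C_j\cap\mathbb B_1$ to $\mathbb R^N$ contains $\mathcal C\cap\mathbb B_{1/2}$. So $c\le\theta_j\le C$, and the set $E_{j,R}=M_j\cap\mathbb B_R$ satisfies
$$|\operatorname{vol}(E_{j,R})-\theta_jR^N|\le C,\qquad\operatorname{Per}(E_{j,R})\le N\theta_jR^{N-1}$$
for $R>5$. Hence $\delta(E_{j,R})\le CR^{-N}$ for large $R$, uniformly in $j$.

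To bound the asymmetry, observe that $M_j$ is the union of the two graphs $z=\pm\varphi(x)/j$ over $K$, where
$$\varphi(x)=\big(g^{-1}(x_N)^2-|x'|^2\big)^{1/2}.$$
The function $\varphi$ is concave, since its graph is the upper boundary of a convex set, and $0\le\varphi(x)\le|x|$. Let $\hat x$ be the point of the upper graph over $x\in K$. Lifting the segment $[p,x]$ to that graph gives
$$|x-p|\le d_{M_j}(\hat x,\hat p)\le|x-p|+2\max\{|x|,|p|\}/j.\tag{7.1}$$

Fix a large $R$. Along any sequence $j\to\infty$, consider balls $B_{s_j}(o_j)\subset M_j$ with $\operatorname{vol}(E_{j,R}\triangle B_{s_j}(o_j))\le\operatorname{vol}(E_{j,R})/2$. By symmetry we may assume $o_j=\hat p_j$. The radii $s_j$ are bounded by (P1). The points $p_j$ are then bounded, because the balls meet $E_{j,R}$. Pass to a subsequence with $(p_j,s_j)\to(p,s)$.

Projection to $\mathbb R^N$ does not increase volume. So (7.1), Fatou's lemma and Lemma 7.1 give
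$$\liminf_j\operatorname{vol}\big(E_{j,R}\triangle B_{s_j}(o_j)\big)\ge\mu\big(K\cap(\mathbb B_R\triangle\mathbb B_s(p))\big)\ge cR^{N-1}.$$
It follows that $\operatorname{Asym}(E_{j,R})\ge c'/R$ for all $j\ge j(R)$.

In both families the deficits are positive by Theorem A. Letting $R\to\infty$ proves Theorem C. ∎
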